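\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{ass}[theorem]{Assumption}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dig}{\operatorname{dig}}

\begin{document}

\title{A pruned Fourier transform with a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm that approximates any $n^{1-\eta}$ entries of the length-$n$ Fourier transform of a vector with $n^{1-\eta}$ nonzero entries in $O(n^{1-\delta})$ operations, where $\delta>0$ depends only on $\eta$ and the accuracy enters polylogarithmically. The same saving holds on every finite abelian group, and it brings the cost of the nonuniform transform below the space-bandwidth product.
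\end{abstract}

\keywords{pruned FFT -- nonuniform Fourier transform -- Kronecker product -- complexity}

\maketitle

The object of this paper is the partial discrete Fourier transform
\begin{equation}\label{eq:dft}
\hat f(y)=\sum_{x\in X}f(x)\,e(xy/n),\qquad y\in Y,\qquad e(t)=\exp(2\pi i t),
\end{equation}
where $X,Y\subset\{0,\dots,n-1\}$ are arbitrary given sets. Direct summation costs $O(|X||Y|)$ operations, and the fast Fourier transform (FFT) \cite{CT65} costs $O(n\log n)$. Since the input has to be read and the output written, a smaller power of $n$ is possible only if $|X|,|Y|\le n^{1-\eta}$ for some $\eta>0$. The question is whether this necessary condition is also sufficient.

The classical approach is to prune the FFT, that is, to omit the operations that do not connect $X$ to $Y$, see \cite{Mar71,SB93,vdH04}. For general sets the gain stays inside the logarithm \cite{FFTW}. Indeed, for $n=b^2$ the middle layer of the Cooley--Tukey scheme is indexed by the pairs $(x\bmod b,\,y\bmod b)$. All of its $n$ nodes are in use as soon as $X$ and $Y$ meet every residue class modulo $b$, which takes only $\sqrt n$ points. The nonuniform FFT with scattered sources and targets \cite{DR93,LG05} meets the same obstacle: it works on a grid whose size is the space-bandwidth product, however few points there are \cite[Section 3.3]{BMK19}. Faster methods are available under additional hypotheses, for instance if the points lie on curves or surfaces \cite{Ying09}, or if the whole transform is close to a sparse vector \cite{HIKP12}. The recent improvements of the full transform \cite{AR23,OAI26} concern the constant and the power of the logarithm.

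The work closest to ours is on matrix rigidity. Alman and Williams \cite{AW17} wrote the Walsh--Hadamard matrix as the sum of a sparse matrix and a matrix of low rank. Decompositions of this kind were then found for Fourier matrices by Dvir and Liu \cite{DL20}, and for Kronecker products by Alman \cite{Alm21} and Kivva \cite{Kiv21}. Malykhin \cite{Mal26} approximates Fourier matrices by matrices of rank $n^{1-a}$ in a row-wise $\ell^1$ norm. A bound on the rank does not by itself give an algorithm for \eqref{eq:dft}, since the low-rank part must be applied without touching $n$ numbers. In \cite{TP26} the transforms of many sparse vectors are stored as sparse and compressed parts, in an algorithm that also performs a transform of full length. Power savings for selected entries have been obtained for thin matrix products \cite{AV26} and for subset convolution \cite{CIMY26}. To our knowledge, no power saving over the FFT was known for \eqref{eq:dft} with arbitrary sets of size $n^{1-\eta}$.

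We show that the answer to the question is yes. For every $0<\eta<1$ and $|X|,|Y|\le n^{1-\eta}$, the values \eqref{eq:dft} can be computed up to an error $\varepsilon\Vert f\Vert_1$ with
\[
O\big(n^{1-\delta}\log^{C}(2/\varepsilon)\big)\quad\text{operations},\qquad \delta=\frac{10^{-4}\,\eta^3}{\log^2(4/\eta)},\qquad C=C(\eta).
\]
This includes all preprocessing. The precise statements are Theorem \ref{thm:main} for the nonuniform transform and Corollary \ref{cor:dft} for finite abelian groups.

The starting point is an identity for the phase. Let $b\ge2$, $0\le x<b^\rho$ and $0\le\xi<1$, and write $\lfloor x\rfloor=\sum_{j<\rho}x_jb^j$ and $\xi=\sum_{j\ge0}\xi_jb^{-j-1}$ in base $b$. Then
\begin{equation}\label{eq:key}
x\xi\equiv\frac1b\sum_{j=0}^{\rho-1}x_j\xi_j+\{x\}\,\xi+\sum_{j=0}^{\rho-1}\frac{x_j}{b}\,\{b^{j+1}\xi\}\pmod 1 .
\end{equation}
The first sum carries all the fast oscillation and is the phase of a Kronecker product, which we treat exactly. The other terms are bounded and can be expanded in a Taylor series, as in \cite{AD96}; see \cite{RT18,Mal26} for related low-rank corrections. To keep the series short we fix the number $\rho$ of digits, so the Kronecker factors have order about $n^{1/\rho}$. We therefore need a saving that does not depend on the order of the factors, whereas the exponents in \cite{Alm21,Kiv21} tend to zero as the order grows.

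From \cite{AW17,Alm21} we take the observation that a matrix which is triangular for the inclusion order becomes sparse once the indices of atypical Hamming weight are removed. Triangularity is also the basis of trimmed M\"obius inversion \cite{BHKK10}. We add two ingredients. All dense factors are made to act on one small part of the index, so that the rest of the index changes only by triangular operations. The values at the atypical indices are then computed separately and serve as boundary data for a local computation.

\medskip
\textbf{Notation:} Logarithms are to base $2$, and $H(s)=-s\log s-(1-s)\log(1-s)$. We write $\{t\}$ for the fractional part of $t$, $|v|$ for the Hamming weight of a bit string, and $\dist$ for the Hamming distance. The matrix $\one_Z$ is the diagonal projection onto an index set $Z$, and $F_b=(e(xy/b))_{0\le x,y<b}$. An \emph{operation} is an arithmetic operation on scalars, a comparison, an integer part, an evaluation of $e(\cdot)$, or an operation on an index of logarithmic length. Bit operations are counted in Remark \ref{rem:bits}. Vectors are stored as sorted lists of indices and values, so that each access costs a logarithmic factor.

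\section{A pruned algorithm}

We first construct the algorithm for Kronecker products whose factors have equal order. Remark \ref{rem:orders} removes this restriction, and Fourier sums are treated at the end of the section.

\begin{ass}\label{ass}
Let $k\ge2$ and $r,m\ge1$. The matrix
\[
A=\bigotimes_{j=1}^k\bigotimes_{\ell=1}^rA_{j,\ell}
\]
has factors of order $2^m$ with entries in a commutative ring with unit. We set $D=rm$, $n=2^{kD}$ and $Q=2^{km}=n^{1/r}$.
\end{ass}

We are given index sets $X,Y$ and a vector $f$ supported in $X$, and we want $Af$ on $Y$. An index is a $k\times r$ array $z=(z_{j,\ell})$ of words of $m$ bits. Its $j$-th row $z_j\in\{0,1\}^D$ is called the $j$-th \emph{register}. Each of its $r$ \emph{columns} takes $Q$ values.

A \emph{step} is a matrix that acts on one column by a matrix of order $Q$ and as the identity on the other columns. A step has at most $Q$ nonzero entries in each row and in each column. Moreover, every product of steps is a Kronecker product of $r$ matrices of order $Q$, one for each column of the index.

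Let $G_j$ apply $A_{j,1}\otimes\dots\otimes A_{j,r}$ to the \emph{first} register, let $P_j$ exchange the registers $1$ and $j$, and put
\[
\tilde A=G_kP_k\,G_{k-1}P_{k-1}\cdots G_2P_2\,G_1 .
\]
This product brings the registers into the first position one after the other and transforms them there. For $j<k$ the transformed $j$-th register ends in position $j+1$, and the last one stays in position $1$. Hence
\begin{equation}\label{eq:rot}
(Af)(y_1,\dots,y_k)=(\tilde Af)(y_k,y_1,\dots,y_{k-1}).
\end{equation}
It therefore suffices to compute $\tilde Af$ on the rotated set $\tilde Y=\{(y_k,y_1,\dots,y_{k-1}):y\in Y\}$.

Next we factor the exchanges. The exchange of two bits fixes the basis vectors $00$ and $11$. On the span of $10$ and $01$, in this order, it is given by
\begin{equation}\label{eq:swap}
\begin{pmatrix}0&1\\1&0\end{pmatrix}
=\begin{pmatrix}1&0\\-1&1\end{pmatrix}
\begin{pmatrix}-1&1\\0&1\end{pmatrix}
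\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\end{equation}
Extend the three factors by the identity on $00$ and $11$. The outer two never change the second bit from $1$ to $0$, and the middle one never changes it from $0$ to $1$. We apply \eqref{eq:swap} at all $D$ bit positions, taking the first bit from register $1$ and the second from register $j$. This gives $P_j=T_j^{3}T_j^{2}T_j^{1}$. Each of the matrices $G_j$ and $T_j^{i}$ is a product of $r$ steps, one for each column. Thus
\begin{equation}\label{eq:steps}
\tilde A=\Gamma_S\cdots\Gamma_1,\qquad S=(4k-3)r,
\end{equation}
with steps $\Gamma_t$. We write $u_t=\Gamma_t\cdots\Gamma_1f$ and $u_0=f$. These vectors may be dense, and they are never stored.

Fix $0<\theta\le1/12$. We use the set of balanced indices, its complement, and the balanced indices near the data:
\begin{equation}\label{eq:sets}
\begin{aligned}
\Omega&=\big\{z:\ \big||z_j|-D/2\big|\le\theta D\text{ for all }j\ge2\big\},\qquad \cB=\{z:\ z\notin\Omega\},\\
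\cN&=\big\{z\in\Omega:\ \text{there is }z'\in X\cup\tilde Y\text{ with }\dist(z_j,z'_j)\le6\theta D\text{ for all }j\ge2\big\}.
\end{aligned}
\end{equation}
No condition is placed on the first register.

The algorithm has three stages. A first sweep follows $f$ inside $\cN$ and records what flows into $\cB$:
\begin{equation}\label{eq:sweep1}
f_0=\one_{\cN}f,\quad g_0=\one_{\cB}f,\qquad
f_t=\one_{\cN}\Gamma_tf_{t-1},\quad g_t=\one_{\cB}\Gamma_tf_{t-1}\qquad(1\le t\le S).
\end{equation}
The recorded vectors are then carried from $\cB$ to $\cB$ by jumps,
\begin{equation}\label{eq:jump}
h_t=\sum_{a=0}^t\one_{\cB}\,(\Gamma_t\cdots\Gamma_{a+1})\,g_a\qquad(0\le t\le S),
\end{equation}
where the empty product is the identity. Each product in parentheses is applied as a single Kronecker product, without passing through the intermediate times. A second sweep uses the vectors $h_t$ as boundary data:
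\begin{equation}\label{eq:sweep2}
w_0=f_0,\qquad w_t=\one_{\cN}\Gamma_t(w_{t-1}+h_{t-1})\qquad(1\le t\le S).
\end{equation}
The output is the restriction of $w_S+h_S$ to $\tilde Y$.

\begin{remark}[Unequal orders]\label{rem:orders}
Let $A=A_1\otimes\dots\otimes A_p$ have order $n$, with factors of orders between $2$ and $q$. Distribute the factors among $kr$ groups, always adding the next factor to a group whose Kronecker product currently has the smallest order. An empty group has order $1$. The smallest order never exceeds $n^{1/(kr)}$, so every group ends with order at most $qn^{1/(kr)}$.

Choose $m$ minimal with $2^m\ge qn^{1/(kr)}$, and pad the matrix of each group with zeros to order $2^m$. Up to a reordering of the indices, $A$ is a submatrix of a matrix that satisfies Assumption \ref{ass} and has order $n'$, where
\begin{equation}\label{eq:pad}
n\le n'\le(2q)^{kr}n .
\end{equation}
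Since $p\le\log n$, each entry of a padded factor and each translated index costs $O(\log n)$ operations.
\end{remark}

We now turn to the nonuniform sums
\begin{equation}\label{eq:nudft}
\hat f(\xi)=\sum_{x\in X}f(x)\,e(x\cdot\xi),\qquad \xi\in Y,\qquad X\subset\prod_{i=1}^d[0,W_i],\quad Y\subset[0,1)^d,
\end{equation}
where $X$ and $Y$ are finite and $W_i\ge1$. The number $W=W_1\cdots W_d$ is the \emph{space-bandwidth product}. The transform \eqref{eq:dft} is the case $d=1$, $W=n$, $\xi=y/n$.

To verify \eqref{eq:key}, take $\xi_j=\lfloor b\{b^j\xi\}\rfloor$, so that
\[
b^j\xi\equiv\{b^j\xi\}=\frac{\xi_j+\{b^{j+1}\xi\}}{b}\pmod 1 .
\]
Multiplying by the integer $x_j$, summing over $j<\rho$ and adding $\{x\}\xi$ gives \eqref{eq:key}.

Fix $\rho\ge1$ and apply \eqref{eq:key} in the $i$-th coordinate with the base $b_i=\lfloor W_i^{1/\rho}\rfloor+1$. Note that $W_i<b_i^\rho\le2^\rho W_i$. Let $\dig x$ and $\dig\xi$ denote the lists of the $d\rho$ digits that occur in the first sum of \eqref{eq:key}. We obtain
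\begin{equation}\label{eq:sep}
e(x\cdot\xi)=A(\dig\xi,\dig x)\;e\Big(\sum_{l=1}^J\alpha_l(x)\beta_l(\xi)\Big),\qquad A=\bigotimes_{i=1}^dF_{b_i}^{\otimes\rho},
\end{equation}
where $J=d(\rho+1)$ and the functions $\alpha_l,\beta_l$, read off from \eqref{eq:key}, take values in $[0,1)$. Truncating the Taylor series of the last factor before degree $K$ leads to the approximation
\begin{equation}\label{eq:scheme}
\hat f_K(\xi)=\sum_{|\nu|<K}\frac{(2\pi i)^{|\nu|}}{\nu!}\,\beta(\xi)^\nu\,(Af^{\nu})(\dig\xi),\qquad
f^{\nu}(z)=\sum_{\substack{x\in X\\ \dig x=z}}\alpha(x)^\nu f(x),
\end{equation}
where $\nu$ runs over multi-indices of length $J$. Each vector $f^\nu$ has at most $|X|$ nonzero entries, and at most $|Y|$ entries of $Af^\nu$ are needed. We compute them by \eqref{eq:sweep1}--\eqref{eq:sweep2}.

\begin{remark}[General boxes]\label{rem:boxes}
Suppose that the sources lie in a box with sides $a_i$ and the targets in a box with sides $s_i$. Moving a corner of each box to the origin changes the kernel by phases that depend on $x$ alone or on $\xi$ alone. Choose $\lambda_i>s_i$ with $a_i\lambda_i\le1+a_is_i$, and replace the $i$-th coordinates of $x$ and $\xi$ by their multiples with $\lambda_i$ and $1/\lambda_i$, respectively. The sums then take the form \eqref{eq:nudft} with $W=\prod_i(1+a_is_i)$.
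\end{remark}

\section{Error and complexity analysis}

In Section \ref{sec:kron} we show that \eqref{eq:sweep1}--\eqref{eq:sweep2} is exact and bound its cost, with an exponent that is independent of the order of the factors. In Section \ref{sec:four} this independence allows us to choose the number of digits in \eqref{eq:scheme} after the exponent has been fixed.

\subsection{Analysis for Kronecker products}\label{sec:kron}
Assumption \ref{ass} is in force until Theorem \ref{thm:kron}. We regard $k$, $r$ and $\theta$ as fixed. Implied constants and the exponent $c$ in $\log^cn$ may depend on them, but not on $m$ or on the matrices.

\subsubsection{Correctness}
A \emph{path} is a sequence of indices $z^{(a)},\dots,z^{(b)}$, where $0\le a\le b\le S$, such that $\Gamma_t(z^{(t)},z^{(t-1)})\ne0$ for $a<t\le b$. It is \emph{balanced} if all of its indices lie in $\Omega$.

\begin{lemma}\label{lem:correct}
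We have $h_t=\one_{\cB}u_t$ for all $t$, and $w_S+h_S=\tilde Af$ on $\tilde Y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:local} below, if one end of a balanced path lies in $X\cup\tilde Y$, then the other end lies in $\cN$.

Since $X\cap\Omega\subset\cN$, we have $f=f_0+g_0$. By induction on $t$, every index in the support of $f_t$ is the end, at time $t$, of a balanced path starting in $X$. Every index of $\Omega$ in the support of $\Gamma_tf_{t-1}$ is therefore the end of such a path as well, and so it lies in $\cN$. This shows that the first sweep discards nothing, that is, $\Gamma_tf_{t-1}=f_t+g_t$. A second induction gives
\[
u_t=f_t+\sum_{a=0}^t\Gamma_t\cdots\Gamma_{a+1}\,g_a .
\]
Applying $\one_{\cB}$ proves the first claim.

For the second claim, let $v_t=\one_\Omega u_t-w_t$. Then $v_0=0$, and $u_t=w_t+h_t+v_t$ by the first claim. Comparing $u_t=\Gamma_tu_{t-1}$ with \eqref{eq:sweep2} yields
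\[
v_t=\one_\Omega\Gamma_tv_{t-1}+\one_{\Omega\setminus\cN}\,\Gamma_t(w_{t-1}+h_{t-1}).
\]
Hence every index in the support of $v_S$ is the end of a balanced path, possibly of length zero, that starts in $\Omega\setminus\cN$. Such a path cannot end in $\tilde Y$. Thus $v_S$ vanishes on $\tilde Y$, and $w_S+h_S=u_S=\tilde Af$ there.
\end{proof}

It remains to show that a balanced path cannot travel far.

\begin{lemma}[Locality]\label{lem:local}
If $z$ and $z'$ are the two ends of a balanced path, then $\dist(z_j,z_j')\le6\theta D$ for every $j\ge2$.
\end{lemma}

\begin{proof}
Fix $j\ge2$ and view the $j$-th register as a subset of $\{1,\dots,D\}$. Among the steps in \eqref{eq:steps}, only those of $P_j$ can change it. By the properties of the factors in \eqref{eq:swap}, it can only grow during the steps of $T_j^1$, only shrink during those of $T_j^2$, and only grow during those of $T_j^3$. The path therefore splits into at most three consecutive parts, on each of which the register is monotone with respect to inclusion. On such a part, the distance between the first and the last value is the difference of their weights. This difference is at most $2\theta D$, because both indices lie in $\Omega$.
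\end{proof}

\subsubsection{Cost of the stages}
Set
\begin{equation}\label{eq:exps}
\sigma(k,\theta)=\frac1k+\Big(1-\frac1k\Big)H(6\theta),\qquad \gamma(k,\theta)=\frac{2\theta^2}{k\ln2}.
\end{equation}

\begin{lemma}[Size of the index sets]\label{lem:size}
We have
\[
|\cN|\le(|X|+|Y|)\,n^{\sigma},\qquad|\cB|\le2k\,n^{1-\gamma}.
\]
A sorted list of $\cN$ can be produced with $O((|X|+|Y|)\,n^\sigma\log^cn)$ operations.
\end{lemma}

\begin{proof}
As $6\theta\le1/2$, a Hamming ball of radius $6\theta D$ in $\{0,1\}^D$ has at most $2^{H(6\theta)D}$ elements. Each $z'\in X\cup\tilde Y$ thus accounts for at most $2^D2^{(k-1)H(6\theta)D}=n^\sigma$ indices in \eqref{eq:sets}. To list $\cN$, we enumerate these indices, keep the balanced ones, and sort.

By Hoeffding's inequality \cite{Hoe63}, the proportion of strings $v\in\{0,1\}^D$ with $\big||v|-D/2\big|>\theta D$ is at most $2\exp(-2\theta^2D)=2n^{-\gamma}$. Summing over the registers $j\ge2$ gives the bound on $\cB$.
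\end{proof}

The next lemma is the reason why the atypical indices can be handled cheaply. It is a version of Yates's algorithm \cite{Yat37} for rectangular factors.

\begin{lemma}[Cost of a jump]\label{lem:jump}
Let $M=M_1\otimes\dots\otimes M_r$, where $M_\ell$ is a given matrix of order $Q$ acting on the $\ell$-th column. If $g$ is supported in $\cB$, then $\one_{\cB}Mg$ can be computed with $O(Q|\cB|\log^cn)$ operations.
\end{lemma}

\begin{proof}
Classify the indices according to the weights $|z_{j,\ell}|$ of their words. There are $(m+1)^{kr}=O(\log^cn)$ classes. Each class is contained either in $\Omega$ or in $\cB$. Each class is also a Cartesian product $Z=Z_1\times\dots\times Z_r$ of sets of column values, and these sets can be listed by inspecting all $Q$ values. It is enough to bound the cost for one pair of classes $Z,Z'\subset\cB$.

The submatrix of $M$ with rows in $Z'$ and columns in $Z$ is the Kronecker product of the corresponding $|Z'_\ell|\times|Z_\ell|$ submatrices of the $M_\ell$. We apply these factors one at a time, beginning with all those for which $|Z'_\ell|\le|Z_\ell|$. The length of the current vector first decreases from $|Z|$ and then increases to $|Z'|$, so it never exceeds $|\cB|$. Each entry of each of the $r$ successive vectors is a sum of at most $Q$ products.
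\end{proof}

\subsubsection{Global cost bound}
For $0<\eta<1$ define
\begin{equation}\label{eq:dstar}
\delta_*(\eta)=\sup_{k\ge2,\ 0<\theta\le1/12}\ \min\big\{\eta-\sigma(k,\theta),\ \gamma(k,\theta)\big\}.
\end{equation}

\begin{lemma}\label{lem:delta}
We have $10^{-4}\eta^3/\log^2(4/\eta)<\delta_*(\eta)\le\eta$.
\end{lemma}

\begin{proof}
The upper bound is clear. Put $L=\log(4/\eta)>2$, and choose $k=\lceil3/\eta\rceil\le4/\eta$ and $\theta=\eta/(72L)$. For $s=6\theta=\eta/(12L)$ we have
\[
H(s)\le s\log(\mathrm e/s)=s\big(\log(3\mathrm e)+L+\log L\big)\le4Ls=\eta/3 .
\]
Hence $\eta-\sigma\ge\eta/3$. Moreover,
\[
\gamma\ge\frac{2}{\ln 2}\cdot\frac{\eta^2}{72^2L^2}\cdot\frac\eta4>\frac{10^{-4}\eta^3}{L^2}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:kron}
Let $0<\eta<1$ and $0<\delta<\delta_*(\eta)$. There is a constant $C$ with the following property. Let $A_1,\dots,A_p$ be square matrices over a commutative ring with unit, of orders between $2$ and $q$, and let $n$ be the order of $A=A_1\otimes\dots\otimes A_p$. If $|X|,|Y|\le n^{1-\eta}$ and $f$ is supported in $X$, then the restriction of $Af$ to $Y$ can be computed exactly with
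\[
O\big(q^Cn^{1-\delta}\big)
\]
operations. Both $C$ and the implied constant depend only on $\eta$ and $\delta$.
\end{theorem}

\begin{proof}
Choose $k$ and $\theta$ such that $\delta':=\min\{\eta-\sigma,\gamma\}>\delta$, and then choose $r$ with $1/r<\delta'-\delta$. Since $\gamma<1/4$, we also have $3/r<1-\delta$.

Suppose first that Assumption \ref{ass} holds with these $k$ and $r$. The algorithm is correct by \eqref{eq:rot} and Lemma \ref{lem:correct}. By Lemma \ref{lem:size},
\[
|\cN|+|\cB|=O\big(n^{1-\delta'}\big),
\]
and $\cN$ can be listed within this bound up to logarithmic factors. The number $S$ of steps is a constant. Forming the matrices of order $Q$ that describe the steps and the Kronecker factors of all products $\Gamma_t\cdots\Gamma_{a+1}$ therefore takes $O(Q^3\log^cn)$ operations.

Each of the $2S$ updates in \eqref{eq:sweep1} and \eqref{eq:sweep2} applies one step to a vector supported in $\cN\cup\cB$. It produces at most $Q(|\cN|+|\cB|)$ terms, which are sorted, added and tested for membership in $\cN$ and $\cB$. The $O(S^2)$ terms in \eqref{eq:jump} are covered by Lemma \ref{lem:jump}. As $Q=n^{1/r}$, the total cost is
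\[
O\Big(\big(n^{1-\delta'+1/r}+n^{3/r}\big)\log^cn\Big)=O\big(n^{1-\delta}\big).
\]

In the general case we use Remark \ref{rem:orders}. The padded matrix has order $n'\ge n$, so the hypothesis on $X$ and $Y$ remains valid. Its factors have $kr\,4^m\le krQ$ entries in total, and they can be written down within the above bound with $n'$ in place of $n$. By \eqref{eq:pad}, the theorem holds with $C=kr$.
\end{proof}

\subsection{Analysis for Fourier sums}\label{sec:four}
We can now bound the error and the cost of \eqref{eq:scheme}.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $0<\eta<1$ and $0<\delta<\delta_*(\eta)$. Suppose that the sets in \eqref{eq:nudft} satisfy $|X|,|Y|\le W^{1-\eta}$, and let $0<\varepsilon<1$. Then a deterministic algorithm computes all values $\hat f(\xi)$, $\xi\in Y$, each with error at most $\varepsilon\Vert f\Vert_1$, using
\[
O\big(W^{1-\delta}\log^C(2/\varepsilon)\big)
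\]
operations. Both $C$ and the implied constant depend only on $d$, $\eta$ and $\delta$.
\end{theorem}

\begin{proof}
Fix $\delta'$ with $\delta<\delta'<\delta_*(\eta)$, and let $C'$ be the constant that Theorem \ref{thm:kron} provides for $\eta$ and $\delta'$. We use \eqref{eq:scheme} with
\[
\rho=\Big\lceil\frac{C'}{\delta'-\delta}\Big\rceil,\qquad J=d(\rho+1),\qquad K=\big\lceil35J+\log(1/\varepsilon)\big\rceil .
\]

The phase $\phi=\sum_l\alpha_l(x)\beta_l(\xi)$ in \eqref{eq:sep} is real and lies in $[0,J]$. By Taylor's formula,
\[
\Big|e(\phi)-\sum_{s<K}\frac{(2\pi i\phi)^s}{s!}\Big|\le\frac{(2\pi J)^K}{K!}\le\Big(\frac{2\pi\mathrm eJ}{K}\Big)^K\le2^{-K}\le\varepsilon .
\]
Expanding the powers $\phi^s$ by the multinomial theorem gives the coefficients in \eqref{eq:scheme}. Since the entries of $A$ have modulus one, it follows that
\[
|\hat f(\xi)-\hat f_K(\xi)|\le\varepsilon\Vert f\Vert_1\qquad\text{for all }\xi\in Y .
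\]

The matrix $A$ in \eqref{eq:sep} has order $n$ with $W\le n\le2^{d\rho}W$, and its factors have order at most $q=2W^{1/\rho}$. In particular $|X|,|Y|\le n^{1-\eta}$. By Theorem \ref{thm:kron} and the choice of $\rho$, the required entries of one vector $Af^\nu$ cost
\[
O\big(q^{C'}n^{1-\delta'}\big)=O\big(W^{C'/\rho+1-\delta'}\big)=O\big(W^{1-\delta}\big)
\]
operations. This bound also covers the computation of the matrices $F_{b_i}$. Forming $f^\nu$ and the weights in \eqref{eq:scheme} takes $O(KW^{1-\eta}\log n)$ further operations, and $\delta<\eta$. There are at most $K^J$ multi-indices $\nu$, so the claim holds with $C=J+1$.
\end{proof}

The number $\rho$ in this proof does not depend on the dimension. On a finite group this lets us drop the restriction to a fixed number of coordinates.

\begin{corollary}\label{cor:dft}
Let $0<\eta<1$, $0<\delta<\delta_*(\eta)$ and $0<\varepsilon<1$. Let $G=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_p}$, with all $n_i\ge2$, be an abelian group of order $n$. If $X,Y\subset G$ have at most $n^{1-\eta}$ elements each, then the values
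\[
\hat f(y)=\sum_{x\in X}f(x)\,e\Big(\sum_{i=1}^p\frac{x_iy_i}{n_i}\Big),\qquad y\in Y,
\]
can be computed deterministically, each with error at most $\varepsilon\Vert f\Vert_1$, using
\[
O\big(n^{1-\delta}\log^C(2/\varepsilon)\big)
\]
operations. Both $C$ and the implied constant depend only on $\eta$ and $\delta$. In particular, this holds for \eqref{eq:dft} with every length $n$.
\end{corollary}

\begin{proof}
Take $\delta'$ and $\rho$ as in the proof of Theorem \ref{thm:main}. Fewer than $\rho$ of the numbers $n_i$ exceed $n^{1/\rho}$. In these coordinates we apply \eqref{eq:key} with $W_i=n_i$, the target $y_i/n_i$ and the base $b_i$ chosen as before. In every other coordinate we keep $F_{n_i}$ as a Kronecker factor, and $x_i$ and $y_i$ as single digits.

This gives a representation of the form \eqref{eq:sep} with $J\le\rho(\rho+1)$. The matrix $A$ has order between $n$ and $2^{\rho^2}n$, and its factors have order at most $2n^{1/\rho}$. The estimates in the proof of Theorem \ref{thm:main} now apply with $W=n$.
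\end{proof}

\begin{remark}[Finite precision]\label{rem:bits}
The saving does not rely on exact arithmetic. Let $\Vert f\Vert_1\le1$, and let the data be rational numbers of $O(\log(2W/\varepsilon))$ bits, so that the digits in \eqref{eq:sep} are found exactly. The entries of the steps have modulus at most one, and the Kronecker factors of the jumps have entries of modulus at most $Q^S$. Hence $Af^\nu$ is obtained from $f^\nu$ by a bounded number of linear maps whose dimensions and entries are at most $(2W)^{O(1)}$. The weights in \eqref{eq:scheme} have total modulus at most $\exp(2\pi J)$.

Rounding errors are therefore amplified by at most a fixed power of $2W/\varepsilon$, and fixed-point arithmetic with $O(\log(2W/\varepsilon))$ bits suffices. Powers of $\log W$ can be absorbed because $\delta$ ranges over an open interval. Thus Theorem \ref{thm:main} and Corollary \ref{cor:dft} also hold for bit operations, with a larger $C$.
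\end{remark}

\section{Examples}

The savings are small and the constants are large, so the results are asymptotic in nature and we report no numerical experiments. The following examples show what they give in three standard situations.

\begin{example}[The point where the classical methods meet]
If $|X|=|Y|=N$ and $n=N^2$, then direct summation and the FFT both have exponent $2$ in $N$. Take $\eta=1/2$, $k=6$ and $\theta=0.013$ in \eqref{eq:dstar}. Then $H(6\theta)<0.396$, so $\sigma<0.497$, while $\gamma>8.1\cdot10^{-5}$. By Corollary \ref{cor:dft}, every $N\times N$ submatrix of $F_{N^2}$ can be applied to a vector with $O(N^{1.99984}\log^C(2/\varepsilon))$ operations.

The structure of the twiddle factors is essential here. Let $X=Y=\{0,\dots,N-1\}$, and replace the $N^2$ twiddle factors of the two-stage Cooley--Tukey scheme by arbitrary numbers. These numbers are then exactly the entries of the submatrix, and all of them have to be read.
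\end{example}

\begin{example}[Dirichlet polynomials]
Consider the sums $\sum_{j\le N}a_jj^{-it}$ at $M$ arbitrary heights $t\in[0,T]$, with the numbers $\ln j$ given. The method of Odlyzko and Sch\"onhage \cite{OS88} interpolates from a grid of $T^{1+o(1)}$ heights. By Remark \ref{rem:boxes}, the sums have the form \eqref{eq:nudft} with $T\le W=O(T\log T)$ whenever $N\le T$. If $M,N\le T^{1-\eta}$, Theorem \ref{thm:main} therefore evaluates them with $O(T^{1-\delta}\log^C(2/\varepsilon))$ operations for every $\delta<\delta_*(\eta)$.
\end{example}

\begin{example}[Exact transforms]
Evaluation of polynomials in $p$ variables over $\mathbb F_q$, of degree less than $q$ in each variable, is the $p$-th Kronecker power of a Vandermonde matrix of order $q$. By Theorem \ref{thm:kron}, such a polynomial with at most $q^{(1-\eta)p}$ terms can be evaluated at any $q^{(1-\eta)p}$ points of $\mathbb F_q^p$ with $O(q^{(1-\delta)p+C})$ operations. The theorem likewise gives exact pruned Walsh--Hadamard transforms.

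For cyclic groups of prime or prime power order our algorithm is approximate, and we do not know whether an exact arithmetic algorithm with a power saving exists. The best value of $\delta$, which lies between $\delta_*(\eta)$ and $\eta$, also remains open.
\end{example}

\end{document}
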